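\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand\E{{\mathbb E}}
\newcommand\N{{\mathbb N}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\one{{\mathbf 1}}
\newcommand\sA{{\mathcal A}}
\newcommand\sC{{\mathcal C}}
\newcommand\sG{{\mathcal G}}
\newcommand\sT{{\mathcal T}}

\begin{document}
\title{\textbf{Scenery reconstruction from observations by a centered random walk on the line or in the plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Color the sites of $\Z^d$ in an i.i.d.\ way and record the colors met by an
independent random walk. We ask whether this record determines the coloring
up to symmetry. On $\Z$ we show that it does for every irreducible walk of
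mean zero when there are at least three colors. Two colors suffice if the
steps have a moment of some order $p>1$. Two colors also suffice for simple
random walk on $\Z^2$. Recurrence alone is not enough: we construct a
symmetric recurrent walk on $\Z$ for which reconstruction is impossible,
answering a question of den Hollander and Steif.
\end{abstract}

\section{Introduction}

Let $q\ge2$ and let $\xi:\Z^d\to\{1,\dots,q\}$ be an i.i.d.\ coloring, called
the scenery, in which every color has positive probability. Let $S$ be an
independent random walk with $S_0=0$. An observer is told the colors
$\chi_t:=\xi(S_t)$, $t\ge0$, but not the positions. Scenery reconstruction is
the task of recovering $\xi$ from these observations. The walk must be
recurrent, and $\xi$ can only be recovered up to symmetries of the lattice. A
null set of sceneries must also be excluded, as Lindenstrauss \cite{Lin} showed.

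The problem goes back to den Hollander and Keane and to Benjamini and Kesten;
see the survey \cite{dHS06}. The first results concerned telling two given
sceneries apart \cite{BK,Kes96}. Matzinger \cite{Mat99,Mat05} then
reconstructed sceneries with three and with two colors from simple random walk
on $\Z$. L\"owe, Matzinger and Merkl \cite{LMM} allowed bounded jumps, provided
there are more colors than possible steps. Lember and Matzinger treated two
colors for a class of walks with bounded jumps; see \cite{LeM} and
\cite[Theorem 3.3]{dHS06}. In the plane, L\"owe and Matzinger \cite{LoM}
obtained reconstruction from simple random walk when the number of colors is
very large.

Unbounded jumps were considered by Hart, Machado and Matzinger \cite{HMM}.
They assume five equally likely colors and a symmetric walk on $\Z$ whose
steps are $\pm1$ with probability close to one and have exponential tails with
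a large rate. Den Hollander and Steif \cite[Section 4, Question 7]{dHS06} asked
whether reconstruction is possible for every recurrent walk and every i.i.d.\
scenery.

Our setting is as follows. Let $X$ be a step of the walk, $\mu$ its law and
$\varphi(\theta)=\E e^{i\theta\cdot X}$. The support of $\mu$ is always assumed
to generate $\Z^d$. We suppose that either
\begin{equation}\label{H1}
d=1,\qquad \E|X|<\infty,\qquad \E X=0,
\end{equation}
or
\begin{equation}\label{H2}
d=2,\quad \E|X|^2<\infty,\quad \E X=0,\quad
\mbox{all level sets of $\varphi$ are null.}
\end{equation}
The last requirement holds whenever $X$ has an exponential moment, since
$\varphi$ is then real analytic. The \emph{period} $\kappa$ of the walk is the
index of the subgroup generated by the differences of points in the support of
$\mu$. We write $\xi\approx\xi'$ if $\xi'(\gamma x+z)=\xi(x)$ for all $x$, for
some $z\in\Z^d$ and some $\gamma$. Here $\gamma=\pm1$ if $d=1$, and $\gamma$ is
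an automorphism of $\Z^2$ preserving $\mu$ if $d=2$.

\begin{theorem}\label{main}
Assume (\ref{H1}) or (\ref{H2}), and at least one of the following:
\begin{itemize}
\item[(a)] $q\ge3$;
\item[(b)] $\kappa\ge2$;
\item[(c)] $d=1$ and $\E|X|^p<\infty$ for some $p>1$.
\end{itemize}
Then there is a measurable map
$\sA:\{1,\dots,q\}^\N\to\{1,\dots,q\}^{\Z^d}$ with
$$P\bigl(\sA(\chi_0,\chi_1,\dots)\approx\xi\bigr)=1.$$
\end{theorem}

By (a), all the assumptions on the walk in \cite{HMM} can be replaced by
irreducibility and $\E X=0$, and three colors with arbitrary probabilities are
enough. By (c), two colors are enough for every irreducible centered walk of
finite variance on $\Z$. Case (b) includes simple random walk on $\Z^2$ with
two colors. Some condition on the jumps is necessary, so the answer to the
question of den Hollander and Steif is negative.

\begin{theorem}\label{counter}
For every color distribution there is a symmetric irreducible recurrent random
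walk on $\Z$ for which no such map $\sA$ exists.
\end{theorem}

We do not settle the case of two colors and $\kappa=1$ when $d=2$, or when
$d=1$ and no moment beyond the first is finite. Nor do we know whether the
condition on level sets in (\ref{H2}) is needed. The map $\sA$ is defined
through conditional distributions, and we make no claim about efficiency.

The proof is organized around the mutual information
$$J_n:=I(\xi;\chi_0,\dots,\chi_{n-1})$$
and the condition
\begin{equation}\label{info}
\limsup_{n\to\infty}\frac{J_n}{\log n}=\infty\qquad
\mbox{for each of the walks $S$ and $-S$.}
\end{equation}
Section~\ref{simple} uses (\ref{info}) to solve three simpler problems.
Section~\ref{two} deduces that two sceneries drawn independently from the
conditional law given the observations are equivalent. Section~\ref{growth}
proves (\ref{info}), and is the only place where (a)--(c) are used. The two
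theorems are then proved in Sections~\ref{whole} and~\ref{fails}.

\section{Three simpler problems}\label{simple}

In this section and the next we assume (\ref{info}), together with (\ref{H1})
or (\ref{H2}). In particular the walk is recurrent.

Let $\Omega$ be the space of sceneries and $(T_x\xi)(y):=\xi(x+y)$. We extend
the walk to all times $t\in\Z$, so that $\eta_t:=T_{S_t}\xi$ is a stationary
Markov chain. Put
$$\chi:=(\chi_t)_{t\in\Z},\quad\chi^+:=(\chi_t)_{t\ge0},\quad
\chi^-:=(\chi_{-t})_{t\ge0},\quad\chi^n:=(\chi_t)_{0\le t<n}.$$
Let $P_{\xi,x}$ be the law of $\chi^+$ when the scenery is $\xi$ and the walk
starts at $x$. We write $B(R)$ for the ball of radius $R$ in the maximum norm,
and fix $e\ne0$ with $\mu(e)>0$. Constants $c,C$ depend only on $\mu$ and the
color distribution. The first moment gives
\begin{equation}\label{exit}
P\Bigl(\max_{0\le t\le n}|S_t|>R\Bigr)\le Cn/R.
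\end{equation}

\subsection{Recognizing a known piece of scenery}

\begin{definition}
An \emph{$n$-test} is a set $\sT\subset\Omega\times\{1,\dots,q\}^n$ which
depends on the scenery only through its restriction to $B(n^4)$. Its
\emph{size} is $\max_wP((\xi,w)\in\sT)$. Its \emph{power} is the probability
that $(\xi,\chi^n)\in\sT$ and $S_t\in B(n^4)$ for all $0\le t<n$.
\end{definition}

The following lemma does not use (\ref{info}).

\begin{lemma}\label{test}
If $J_n$ exceeds a suitable constant, there are an integer $j\in[J_n/4,Cn]$ and
an $n$-test of size at most $2e^{-j}$ and power at least $1/(2j^2)$.
\end{lemma}

\begin{proof}
Let $p(w):=P(\chi^n=w)$ and $p(w\mid\xi):=P(\chi^n=w\mid\xi)$. By considering
the path all of whose steps equal $e$, we get $p(w)\ge\exp(-Cn)$. So
$L:=\log\bigl(p(\chi^n\mid\xi)/p(\chi^n)\bigr)\le Cn$. With
$j_0:=\lceil J_n/4\rceil$ we have
$J_n=\E L\le j_0+\sum_{j\ge j_0}P(L\ge j)$. Hence $P(L\ge j)\ge j^{-2}$ for
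some $j\in[j_0,Cn]$.

Let $H$ be the event that $S_t\in B(n^4)$ for $0\le t<n$, let
$g(\xi,w):=P(\chi^n=w,H\mid\xi)$, and put
$\sT:=\{g(\xi,w)\ge e^jp(w)/2\}$. Markov's inequality bounds the size. The pair
$(\xi,\chi^n)$ is accepted when $L\ge j$ and $P(H\mid\xi,\chi^n)\ge1/2$. The
power is therefore at least $j^{-2}-3P(H^c)$, and $P(H^c)\le Cn^{-3}$.
\end{proof}

\subsection{Locating the walk in a known scenery}

We now amplify a test by requiring it to succeed in many disjoint places.
Multiscale arguments of this kind go back to Kalikow \cite{Kal}; see also
\cite{dHS97}. A related amplification of rare blocks with high likelihood
appears in the work of Junk and Lacoin \cite{JL} on directed polymers.

\begin{lemma}\label{locate}
There are increasing Borel sets $A_k$ with $P((\xi,\chi^+)\in A_k)\to1$ such
that, for every $k$, the set $\{x:(T_x\xi,\chi^+)\in A_k\}$ is a.s.\ finite.
The same holds for $\chi^-$, with other sets $A_k^-$.
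\end{lemma}

\begin{proof}
Call an $n$-test good if its size is at most $n^{-1000}$ and its power is at
least $n^{-3}$. By (\ref{info}) and Lemma~\ref{test}, good tests exist for
arbitrarily large $n$.

Given a good $n$-test $\sT$ with $n$ large, let $n':=n^{40}$. In a word of
length $n'$ consider the $n^4$ blocks of length $n$ which begin at the
multiples of $n^{36}$. The $n'$-test $\sT'$ accepts if there are $80$ of these
blocks $w_i$, and disjoint boxes $x_i+B(n^4)\subset B(n'^4)$, such that
$(T_{x_i}\xi,w_i)\in\sT$ for every $i$. By independence of the scenery in
disjoint boxes, its size is at most
$$\bigl(n^4(2n^{160}+1)^2n^{-1000}\bigr)^{80}\le n'^{-1000}.$$

To bound the power, center a box of radius $n^4$ at the position of the walk at
the start of each block. Since $\max_xP(S_t=x)\le Ct^{-1/2}$, these boxes are
disjoint except with probability $Cn^8n^8n^{-18}$. Say that a block succeeds if
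the walk stays in its box during the block and $\sT$ accepts it there. Given a
path for which the boxes are disjoint, the successes are independent, and the
probability of each depends only on the steps inside its block. So the
probability of disjoint boxes and fewer than $80$ successes is at most
$P({\rm Bin}(n^4,n^{-3})<80)$. With (\ref{exit}), the power of $\sT'$ is at
least $1-1/n$.

Iteration gives good $n_i$-tests $\sT_i$, with $n_{i+1}=n_i^{40}$, whose powers
tend to one summably fast. Let $A_k$ be the set of pairs accepted by every
$\sT_i$ with $i\ge k$. Suppose the walk stays in $B(n_i^4)$ before time $n_i$.
Given the path, $\chi^{n_i}$ is then independent of the scenery in
$x+B(n_i^4)$ whenever $|x|>2n_i^4$. So $\sT_i$ accepts $(T_x\xi,\chi^{n_i})$
for some $x$ with $2n_i^4<|x|\le2n_{i+1}^4$ with conditional probability at most
$Cn_i^{320-1000}$. The Borel--Cantelli lemma finishes the proof for $\chi^+$.
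For $\chi^-$, use the walk $-S$.
\end{proof}

\subsection{Predicting the observations when the scenery is unknown}

Let $\sG_n:=\sigma(\chi^-;\ \eta_t,\ t\le-n)$ and $\sG:=\bigcap_n\sG_n$. Let
$\nu$ be the conditional law of $\xi$ given $\sG$.

\begin{lemma}\label{predict}
Almost surely $\nu$ is concentrated on the translates of $\xi$. Moreover,
$\chi^+$ and $\sG$ are conditionally independent given $\chi^-$. Consequently
there is a.s.\ a probability vector $\pi$ on $\Z^d$ such that
\begin{equation}\label{mixture}
P(\chi^+\in\cdot\mid\chi^-)=\sum_x\pi(x)P_{\xi,x}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu_n$ be the law of $\xi$ given $\sG_n$, and let $\tilde\xi$ be a
conditionally independent sample from $\nu_n$. Both $\xi$ and $\tilde\xi$ are
translates of $\eta_{-n}$, and $(\tilde\xi,\chi^-)$ has the same law as
$(\xi,\chi^-)$. Given $\varepsilon>0$, choose $k$ with
$P((\xi,\chi^-)\in A_k^-)\ge1-\varepsilon$. Then choose $R$ so that
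$\{x:(T_x\xi,\chi^-)\in A_k^-\}\subset B(R)$ with probability at least
$1-\varepsilon$. The finite set $F:=\{T_x\xi:|x|\le R\}$ satisfies
$\E\nu_n(F)=P(\tilde\xi\in F)\ge1-3\varepsilon$ for every $n$. By backward
martingale convergence, $\nu_n\to\nu$ weakly a.s. Since $F$ is closed,
$\E\nu(F)\ge1-3\varepsilon$. This proves the first assertion.

The Markov property and stationarity give, for all $k$ and $n$,
\begin{align*}
I(\chi_1,\dots,\chi_k;\sG\mid\chi^-)
&\le H(\chi_1,\dots,\chi_k\mid\chi_{-n},\dots,\chi_0)\\
&\qquad-H(\chi_1,\dots,\chi_k\mid\eta_{-n},\chi_{-n},\dots,\chi_0)\\
&=J_{n+k+1}-J_{n+1}.
\end{align*}
By recurrence,
$J_n\le I(\xi;\chi^n\mid S)\le\E|\{S_0,\dots,S_{n-1}\}|\log q=o(n)$. So the
left-hand side is zero, which is the second assertion. Finally, the law of
$\chi^+$ given $\sG$ is $\int P_{\eta,0}\,\nu(d\eta)$, and (\ref{mixture})
follows.
\end{proof}

\section{Two sceneries which explain the same observations}\label{two}

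Let $\xi'$ be a conditionally independent copy of $\xi$ given the two-sided
record $\chi$. This section proves the following.

\begin{proposition}\label{same}
Almost surely $\xi'\approx\xi$.
\end{proposition}

\subsection{An intertwining operator}

On $\ell^2=\ell^2(\Z^d)$ let $(Kf)(x):=\sum_y\mu(y)f(x+y)$. For a color $a$, let
$D_a$ and $D_a'$ be multiplication by $\one_{\xi(x)=a}$ and by
$\one_{\xi'(x)=a}$. We consider operators on $\ell^2\oplus\ell^2$ which depend
measurably on $(\xi,\xi')$. Such an operator is \emph{equivariant} if replacing
$(\xi,\xi')$ by $(T_x\xi,T_y\xi')$ conjugates it by the translation
$T_x\oplus T_y$. We use the same word for its four blocks.

\begin{lemma}\label{invariant}
Let $F\ge0$ be a Borel function on $\Omega^2$ which is invariant under
translations of its second argument. Then $\E F(T_x\xi,\xi')=\E F(\xi,\xi')$ for
every $x$.
\end{lemma}

\begin{proof}
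We may take $F$ bounded. Let $\nu_\chi$ be the law of $\eta_0$ given $\chi$, and
put $H(\eta,\chi):=\int F(\eta,\eta')\,\nu_\chi(d\eta')$. Shifting $\chi$ in
time replaces $\nu_\chi$ by the conditional law of $\eta_1$, which is a
translate of $\eta_0$. So for almost every $\chi$ and all $\eta$, the value
$H(\eta,\chi)$ is unchanged by this shift.

The time shift on two-sided paths is ergodic for the invariant measure
$\sum_zP(z+S\in\cdot)$. Indeed, almost every path visits $0$ infinitely often in
both time directions, and the excursions from $0$ are i.i.d. Hence, for almost
every $\xi$, the variable $H(T_x\xi,\xi\circ(z+S))$ is a.s.\ equal to a constant
which does not depend on $z$. Comparing $z=0$ with $z=x$,
$$\E F(T_x\xi,\xi')=\E H(T_x\xi,\xi\circ S)=\E H(T_x\xi,(T_x\xi)\circ S)
=\E F(\xi,\xi').\qedhere$$
\end{proof}

\begin{lemma}\label{intertwiner}
There is an equivariant contraction $U$ from the first copy of $\ell^2$ to the
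second such that a.s.
$$U\ne0,\qquad UK=KU,\qquad UD_a=D_a'U\quad\mbox{for every color }a.$$
Moreover, a.s.\ there is a neighborhood of $0$ in the torus such that
$U\one_O\ne0$ for every nonempty open set $O$ inside it of the form
$\varphi^{-1}(B)$, $B$ Borel. Here $\one_O$ acts as a Fourier multiplier.
\end{lemma}

\begin{proof}
\emph{Construction.} Let $B_{k,R}(\xi)$ be the set of records $\chi^+$ such
that $(\xi,\chi^+)\in A_k$ and $(T_x\xi,\chi^+)\notin A_k$ for all $|x|>R$. For
any scenery and record, the set of $x$ with $\chi^+\in B_{k,R}(T_x\xi)$ has
diameter at most $R$. Translation invariance therefore gives
$$\E\sum_xP_{\xi,x}(B_{k,R}(\xi))\le(R+1)^d.$$
For an event $B$ put $\beta_B(x):=P_{\xi,x}(B)$ and
$\beta'_B(x):=P_{\xi',x}(B)$. Both are a.s.\ summable for each of the countably
many events
\begin{equation}\label{markers}
B=B_{k,R}(T_x\xi)\cap B_{k',R'}(T_y\xi').
\end{equation}
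Let $M$ be the smallest closed subspace of $\ell^2\oplus\ell^2$ which contains
these vectors $(\beta_B,\beta_B')$ and is invariant under
${\bf K}:=K\oplus K$ and all $D_a\oplus D_a'$. Its orthogonal projection $Q$ is
equivariant. Let $U:=Q_{21}$.

Applying ${\bf K}$ to $(\beta_B,\beta'_B)$ shifts the event $B$ in time, and
applying $D_a\oplus D'_a$ intersects it with $\{\chi_0=a\}$. So $M$ is spanned
by vectors of the form $(\beta_B,\beta_B')$. By (\ref{mixture}), applied to both
sceneries,
$$\sum_x\pi(x)P_{\xi,x}=\sum_x\pi'(x)P_{\xi',x}$$
for some probability vectors $\pi,\pi'$. Thus $(\pi,-\pi')\perp M$. By
Lemma~\ref{locate}, this common measure gives full mass to the union of the
events (\ref{markers}). Hence $\langle\pi,\beta_B\rangle>0$ for one of them. If
$U$ were zero, then $(\beta_B,0)$ would belong to $M$, a contradiction.

\emph{Commutation.} The subspace $M$ is invariant under the self-adjoint
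operators $D_a\oplus D_a'$, so $Q$ commutes with them. For symmetric walks the
same applies to ${\bf K}$. In general we use a trace built by mass transport, as
in \cite{AL}. Define measures on $\Omega^2$ by
$$\int F\,d\lambda_1=\E\sum_yF(\xi,T_y\xi'),\qquad
\int F\,d\lambda_2=\E\sum_xF(T_x\xi,\xi').$$
By Lemma~\ref{invariant} and the symmetry between $\xi$ and $\xi'$, both are
invariant under translations of either coordinate. It follows that they have
the same null sets. They are $\sigma$-finite, because $|U(0,0)|^2$ is integrable
and its translates do not all vanish. So $h:=d\lambda_2/d\lambda_1$ is positive,
finite and invariant. For a uniformly bounded equivariant operator $A$ put
$$\tau(A):=\E\,\frac{hA_{11}(0,0)+A_{22}(0,0)}{1+h}.$$
Then $\tau(A^*A)=\tau(AA^*)$. To see this, expand both sides as sums of squared
matrix entries. The terms from the diagonal blocks agree by
Lemma~\ref{invariant}, and the others by the definition of $h$.
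Lemma~\ref{invariant} also shows that $\tau(AA^*)=0$ implies $A=0$ a.s. Since
${\bf K}$ is normal and ${\bf K}Q=Q{\bf K}Q$,
$$\tau(Q{\bf K}{\bf K}^*Q)=\tau(Q{\bf K}^*{\bf K}Q)
=\tau(Q{\bf K}^*Q{\bf K}Q)=\tau(Q{\bf K}Q{\bf K}^*Q).$$
Thus $Q{\bf K}(1-Q)=0$, and $Q$ commutes with ${\bf K}$.

\emph{The last assertion.} The multiplier $\one_O$ is a spectral projection of
$K$, so $Q$ commutes with $\one_O\oplus\one_O$. If $U\one_O=0$, then
$(\one_O\beta_B,0)\in M$ and so $\langle\pi,\one_O\beta_B\rangle=0$. This is
impossible for $O$ close to $0$, because the Fourier transforms of $\pi$ and
$\beta_B$ are continuous and positive at $0$.
\end{proof}

\subsection{Multipliers which commute with $U$}

We identify a convolution operator with its kernel on $\Z^d$ and with its
multiplier on the torus, which carries normalized Lebesgue measure. Let $\sC$ be
the algebra of non-random bounded multipliers which a.s.\ commute with $U$. It
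is closed under bounded a.e.\ limits and, by Fuglede's theorem, under adjoints.
So it contains all bounded Borel functions of its elements, in particular of
$\varphi$. By separability, one null set serves for all of $\sC$.

Let $V(x)$ be the variable $\one_{\xi(x)=1}$, normalized to have mean $0$ and
variance $1$. We also write $V$ for multiplication by it. Let $\Pi$ be the set
of $\theta$ at which the level set of $\varphi$ is null. The next lemma uses the
familiar operator-algebraic device of compressing by a fine partition; compare
\cite{Popa}.

\begin{lemma}\label{average}
Let $a_1,\dots,a_k\in\sC$ have summable kernels and let
$W:=Va_1V\cdots a_kV$. Then $\one_\Pi\E W\in\sC$.
\end{lemma}

\begin{proof}
Partition $\Pi$ into finitely many preimages under $\varphi$, each of measure at
most $\varepsilon$, and let $\Pi_i\in\sC$ be the corresponding projections. Then
$U$ intertwines $\sum_i\Pi_iW\Pi_i$ with the same expression for $\xi'$.

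The operator $W-\E W$ is a linear combination, with summable coefficients, of
operators $Y$ of the following form: a translation followed by multiplication
by $y(T_x\xi)$, where $y$ is centered, uniformly bounded and depends on at most
$k+1$ sites. The field $y(T_x\xi)$ has spectral density at most $C_k$, so
$$\E\Bigl\|\sum_i\Pi_iY\Pi_i\delta_x\Bigr\|^2
\le C_k\sum_i|\Pi_i|^2\le C_k\varepsilon,$$
where $|\Pi_i|$ is the measure of the $i$-th set. Hence, along a deterministic
sequence of partitions, $\sum_i\Pi_iW\Pi_i$ converges strongly a.s.\ to the
multiplier $\one_\Pi\E W$. The same is true for $\xi'$.
\end{proof}

For $\gamma\in GL_d(\Z)$ let $R_\gamma\delta_x:=\delta_{\gamma x}$. On the
torus, $\gamma$ acts by its transpose.

\begin{lemma}\label{single}
Let $\Gamma\subset GL_d(\Z)$ be a finite group and $O$ a $\Gamma$-invariant open
set. If $\sC$ contains every $\Gamma$-invariant multiplier supported in $O$,
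then a.s.\ $U\one_O=mR_\gamma$ for some $\gamma\in\Gamma$ and some bounded
multiplier $m$. Both may be random.
\end{lemma}

\begin{proof}
Decomposing over a fundamental domain gives
$U\one_O=\sum_\gamma m_\gamma R_\gamma$. So $U\one_O\delta_x$ is a sum of fixed
$\ell^2$ vectors translated by the points $\gamma x$. Let $x\to\infty$ in such a
way that these points move apart. Then
$\|U\one_O\delta_x\|\to(\sum_\gamma\|m_\gamma\|_2^2)^{1/2}$, while for every $L$
$$\limsup\ \sup_y\|\one_{y+B(L)}U\one_O\delta_x\|\le\max_\gamma\|m_\gamma\|_2,$$
where $\one_{y+B(L)}$ restricts to a box in $\Z^d$. By Lemma~\ref{invariant},
neither the norm nor the supremum has an expectation that depends on $x$. Taking
$x=0$ and letting $L\to\infty$, we get
$\E(\sum_\gamma\|m_\gamma\|_2^2)^{1/2}\le\E\max_\gamma\|m_\gamma\|_2$. So at
most one $m_\gamma$ is nonzero.
\end{proof}

\subsection{Proof of Proposition~\ref{same} in the plane}

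Here $\Pi$ is the whole torus. We use two classical devices from the theory of
Schur rings \cite{Wie}: extraction of level sets and reduction modulo a prime.

Let $a,b\in\sC$ be real summable kernels vanishing at $0$. In
$\E[VaVa^*VbV]$ consecutive sites are distinct, so only the paths $0,x,0,x$
contribute. The kernel of this operator is therefore $a(x)^2b(x)$. By
Lemma~\ref{average}, $\sC$ contains every odd polynomial in $a$, taken
pointwise. Suppose $a\ge0$ and $v>0$. The values of $a$ accumulate only at $0$,
so $\one_{a=v}=a\,\psi(a^2)$ for a continuous $\psi$. Approximating $\psi$
uniformly by polynomials shows that the kernel $\one_{a=v}$ is in $\sC$.

In particular $\one_A\in\sC$ for $A:=\{x\ne0:\mu(x)\ge\varepsilon\}$. Choose
$\varepsilon$ so small that $A$ generates $\Z^2$. For a prime $p$, the
convolution power $\one_A^{*p}$ is congruent modulo $p$ to $\one_{pA}$, where
$pA=\{px:x\in A\}$. Removing the value at $0$ and extracting level sets gives
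$\one_{pA}\in\sC$. By iteration, $\sC$ contains the multipliers
$$\sum_{x\in A}e^{ikx\cdot\theta},\qquad k\ge1.$$

These power sums determine the multiset $\{e^{ix\cdot\theta}:x\in A\}$. For
almost every $\theta$ the map $x\mapsto e^{ix\cdot\theta}$ is injective on
$\Z^2$. If $\theta'$ gives the same multiset as such a $\theta$, there is a
permutation $\sigma$ of $A$ with $e^{ix\cdot\theta'}=e^{i\sigma(x)\cdot\theta}$
on $A$. By injectivity, $\sigma$ preserves all integer relations in $A$. So it
extends to an element $\gamma$ of the finite group
$\Gamma:=\{\gamma\in GL_2(\Z):\gamma A=A\}$, and $\theta'=\gamma^T\theta$. Thus
the power sums separate the orbits of $\Gamma$ outside a null set, and $\sC$
contains all $\Gamma$-invariant multipliers.

By Lemma~\ref{single}, $U=mR_\gamma$. In other words
$U(\gamma x+z,x)=f(z)$ for a nonzero $f\in\ell^2$. Since $UD_a=D_a'U$, any $z$
with $f(z)\ne0$ satisfies $\xi'(\gamma x+z)=\xi(x)$ for all $x$. There is only
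one such $z$, because $\xi'$ a.s.\ has no period. The relation $UK=KU$ now says
that $\gamma$ preserves $\mu$. Hence $\xi'\approx\xi$. \qed

\subsection{Proof of Proposition~\ref{same} on the line}

Now $\varphi$ may be constant on large sets, so we work near $\theta=0$. The
function $\phi:={\rm Re}\,\varphi$ is even and $C^1$, and $\phi<1$ except at
$0$. By Sard's theorem its regular values form a dense open set. Their preimage
is contained in $\Pi$.

\subsubsection*{Step 1: $\sC$ contains every even multiplier supported in $\Pi$}

For a regular value $s<1$ close to $1$, let $\rho(s)$ be the largest
$\theta\in[0,\pi]$ with $\phi(\theta)\ge s$. Then $\phi'(\rho(s))<0$, and the
numbers $\rho(s)$ fill open intervals arbitrarily close to $0$. Let
$a=\psi\circ\phi$, where $\psi$ is smooth, positive on $(s,\infty)$ and zero
elsewhere. The multiplier $a\in\sC$ is even and nonnegative, vanishes for
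$|\theta|>\rho(s)$, and is positive just to the left of $\rho(s)$. It is $C^1$,
so its kernel is summable.

Take $k=2j-1$ such multipliers $a_i$, with radii $\rho_i$ and
$r:=\sum\rho_i<\pi$. Expand the moments $\E[V(x_0)\cdots V(x_k)]$ in cumulants.
This writes $\E W$ as a sum over the partitions of $\{0,\dots,k\}$. In each
term, one site is assigned freely to each block, and $a_i$ joins the blocks of
$i-1$ and $i$. The terms in which $0$ and $k$ share a block are multiples of the
identity. Let $f$ be the sum of the remaining terms. By Lemma~\ref{average},
$\one_\Pi f\in\sC$.

In a remaining term, split the blocks into two groups which separate $0$ from
$k$. Translating one group affects only the kernels $a_i$ which join the two
groups. So the multiplier of the term vanishes when $|\theta|$ exceeds the sum
of the corresponding radii. This sum is at most $r-\min\rho_i$ for some
splitting, unless every $a_i$ crosses every splitting. In that case, splitting
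off the block of $0$ and then the block of $k$ shows that the blocks are the
even and the odd indices. The multiplier of this last term is
$\varkappa_j^2\,a_1*\dots*a_k$, where $\varkappa_j$ is the $j$-th cumulant of
$V(0)$ and $*$ is convolution on the circle. Hence, if $\varkappa_j\ne0$,
\begin{equation}\label{edge}
f=0\mbox{ for }|\theta|>r,\qquad f\ne0\mbox{ for }r-\varepsilon_r<|\theta|<r,
\end{equation}
with some $\varepsilon_r>0$.

Every $r\in(0,\pi)$ arises in this way. Take an open interval of available radii
below $r$, and subtract copies of a very small radius from $r$ until the
remainder lies in that interval. Then subtract some still smaller radii to make
$k=2j-1$ with $\varkappa_j\ne0$. This is possible because a non-Gaussian bounded
variable has infinitely many nonzero cumulants.

For fixed $r_0$, the intervals $(r-\varepsilon_r,r)$ with $r\le r_0$ cover all
but countably many points of $(0,r_0)$, and countably many of them have the same
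union. By (\ref{edge}), $\sC$ contains the indicator of $\Pi\cap[-r_0,r_0]$. This
proves Step~1.

\subsubsection*{Step 2: on some interval of frequencies, $U$ is a translation}

Take a sequence of open intervals of regular values approaching $1$ from below.
Lemma~\ref{single}, with $\Gamma=\{\pm1\}$, applies to each of their preimages
$O$. By Lemma~\ref{intertwiner}, $U\one_O\ne0$ for one of them. If $\gamma=-1$,
reflect $\xi'$ and replace $U$ by $R_{-1}U$. We obtain an open interval $I$ and a
nonzero bounded multiplier $m$ on $I$ such that
\begin{equation}\label{compress}
m\,\one_ID_a\one_I=\one_ID'_a\one_I\,m\qquad\mbox{for every color }a.
\end{equation}

We claim that a multiplier on an interval $I'$ which commutes with
$\one_{I'}D_a\one_{I'}$ is constant. Otherwise its spectral projections give
sets $A,B$ of positive measure with $\one_AD_a\one_B=0$. Every finite pattern
occurs in $\xi$. So, conjugating by translations and taking a strong limit, we
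may replace $D_a$ by the projection onto $\delta_0$. This is absurd, since
$\one_A\delta_0$ and $\one_B\delta_0$ are nonzero.

By (\ref{compress}) and its adjoint, $|m|^2$ commutes with $\one_ID_a\one_I$. We
may therefore normalize so that $|m|=1$. Multiplication by $e^{i\omega x}$
commutes with $D_a$ and $D'_a$. Hence both $m$ and $m(\cdot+\omega)$ satisfy
(\ref{compress}) on $I\cap(I-\omega)$, and by the claim
$\overline{m(\theta)}\,m(\theta+\omega)$ is a.e.\ constant in $\theta$ there.
Averaging in $\omega$ against a smooth function shows that $m$ is smooth, and
differentiating shows that $m'/m$ is constant. Up to a constant factor,
$m(\theta)=e^{-iz\theta}$ for some $z\in\R$.

\subsubsection*{Step 3: the sceneries agree}

Fix a color $a$ and put $\zeta:=\one_{\xi=a}$, $\zeta':=\one_{\xi'=a}$. Let $g$
be a nonzero Schwartz function on $\R$ with Fourier transform supported in $I$,
and let $\Psi:=|g|^2$. Applying (\ref{compress}) to the vectors $g(\cdot-t)$
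gives
\begin{equation}\label{lowpass}
\sum_x\zeta'(x)\Psi(x-z-t)=\sum_x\zeta(x)\Psi(x-t)\qquad(t\in\R).
\end{equation}
This relation passes to limits of joint translates of $(\zeta,\zeta')$. Take a
limit in which $\zeta$ becomes $\delta_0$. Integrating in $t$ shows that $\zeta'$
becomes some $\delta_y$, and then (\ref{lowpass}) forces $z=y\in\Z$. In the same
way, when $\zeta$ becomes $0$, so does $\zeta'$.

The sequence $\zeta'(\cdot+z)-\zeta$ therefore vanishes on arbitrarily long
intervals. By (\ref{lowpass}), its distributional Fourier transform vanishes
near $0$. Szeg\H o's theorem, in the form given by Helson
\cite[Section 6.4]{Hel} (see also \cite{BSW}), states that a finitely valued
sequence on $\Z$ whose Fourier transform vanishes on an arc is periodic. So our
sequence is zero. As $z$ does not depend on the color, $\xi'(\cdot+z)=\xi$. \qed

\section{Growth of the information $J_n$}\label{growth}

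We now prove (\ref{info}) under the hypotheses of Theorem~\ref{main}. These are
the same for $S$ and $-S$, so it is enough to treat $S$. The condition on level
sets is not used. Our lower bounds come from the Donsker--Varadhan inequality:
if $F$ is bounded and $Y'$ is a copy of $Y$ independent of $Z$, then
\begin{equation}\label{DV}
I(Y;Z)\ge\E F(Y,Z)-\E\log\E\bigl[e^{F(Y',Z)}\mid Z\bigr].
\end{equation}

\subsection{Estimates for the walk}

Put
$$p_t(x):=P(S_t=x),\qquad u_t:=\int|\varphi|^t,\qquad G(n):=\sum_{t=0}^nu_t.$$
Then $u_t$ decreases, $\max_xp_t(x)\le u_t$,
$\langle p_s,p_t\rangle\le u_{s+t}$ and $\|p_t\|_2^2=u_{2t}$.

Kesten's inequality \cite{Kes69} implies the following. If i.i.d.\ real
variables have largest atom $\alpha<1$, then a sum of $k$ of them has largest
atom at most $C\alpha/\sqrt{k(1-\alpha)}$, with $C$ absolute. This also applies
on $\Z^2$, which embeds in $\R$ as a group. The largest atom of the
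symmetrization of $S_s$ is $u_{2s}$, and so
\begin{equation}\label{kesten}
u_t\le Cu_s\sqrt{s/t}\qquad(1\le s\le t).
\end{equation}
By the moment assumptions, there is a box $\Lambda_n$ with $|\Lambda_n|\le Cn$
and $P(S_t\in\Lambda_n)\ge1/2$ for $0\le t\le n$. Hence $u_{2n}\ge c/n$, and
\begin{equation}\label{green}
c\log n\le G(n)\le C\sqrt n.
\end{equation}
Let $\ell_n$ be the largest number of visits to one site during $[0,n]$. The
number of visits to $0$ has $k$-th moment at most $k!\,G(n)^k$. A union bound
over the time of the first visit gives
\begin{equation}\label{local}
P(\ell_n>\lambda G(n))\le2(n+1)e^{-\lambda/2}.
\end{equation}

\subsection{A first lower bound}

\begin{proposition}\label{first}
If $\kappa=1$, then $J_n/\log G(n)\to\infty$.
\end{proposition}

In case (c) we may take $p\le2$, and then $\E|S_t|^p\le Ct$ by the von
Bahr--Esseen inequality. So $u_{2t}\ge ct^{-1/p}$ and $G(n)\ge cn^{1-1/p}$. The
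proposition thus gives (\ref{info}) in case (c) when $\kappa=1$.

\begin{proof}
We correlate $N$ local statistics of the record with $N$ local statistics of the
scenery. Constants depend on $N$ only when they carry it as a subscript. Since
$\kappa=1$, we have $|\varphi|<1$ except at $0$.

\emph{The statistics.} The products $V_A:=\prod_{x\in A}V(x)$, $A$ finite, are
orthonormal. Let $f$ be a centered function of $V(S_0),\dots,V(S_{N-1})$. Then
$g:=\E[f\mid\xi]$ has an expansion $\sum_{A\ne\emptyset}\hat g(A)V_A$ with
summable coefficients. Let $\mathbb A$ contain one representative of each
translation class of nonempty finite sets, and put
$$\bar g(A):=\sum_x\hat g(A+x),\qquad A\in\mathbb A.$$
If $f$ is the centered version of $V(S_0)\cdots V(S_{k-1})$, then $\bar g$
vanishes for $|A|>k$ and is positive for some $A$ with $|A|=k$. For
$k=1,\dots,N$ these vectors $\bar g$ are therefore linearly independent.

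So there is a centered $\R^N$-valued function $v$ of $N$ consecutive colors such
that the vectors $\bar g^1,\dots,\bar g^N$ of its coordinates are orthonormal in
$\ell^2(\mathbb A)$. Put $v_t:=v(\chi_t,\dots,\chi_{t+N-1})$ and
$g(\xi):=\E[v_0\mid\xi]$. Choose finitely supported orthonormal vectors $b^i$
with $\sum_i\langle b^i,\bar g^i\rangle>N/2$, and define $w_x\in\R^N$ by
$w_x^i:=\sum_Ab^i(A)V_{A+x}$. The variables $w^i_x$, over all $i$ and $x$, are
orthonormal. Set
$$h_x:=\sum_{t=1}^n\frac{p_t(x)}{G(t)}\,v_t,\qquad
F:=\sum_x\langle h_x,w_x\rangle,\qquad
\Theta:=\sum_{t=1}^n\frac{u_t}{G(t)}\ge\frac12\log G(n).$$

\emph{The mean of $F$.} The function $y\mapsto\E\langle g(\xi),w_y\rangle$ is
summable, with sum greater than $N/2$. So the real part $\psi$ of its Fourier
transform exceeds $N/2$ near $0$. As $u_t/G(t)$ decreases,
\begin{equation}\label{mean}
\E F=\sum_{t=1}^n\frac1{G(t)}\int|\varphi|^{2t}\psi
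\ge\frac N2\sum_{t=1}^n\frac{u_{2t}}{G(t)}-C_N\ge\frac N4\Theta-C_N.
\end{equation}

\emph{The second moment of $h$.} Let $g^-(\eta):=\E[v_0\mid\eta_{N-1}=\eta]$ and
$\Delta(y):=\E\langle g^-(\xi),g(T_y\xi)\rangle$. The functions $g^-$ and $g$
are mixtures of the same local functions, up to translation. So they have the
same vectors $\bar g^i$, and $\Delta$ is summable with sum $N$. For $t\ge N$ the
Markov property gives
$\E\langle v_0,v_t\rangle=\sum_yp_{t-N+1}(y)\Delta(y)$. Fourier inversion yields
$$|\E\langle v_0,v_t\rangle|\le2Nu_t+C_Ne^{-c_Nt}\qquad(t\ge0).$$
Next, $\sum_{s=1}^tu_{t-s}/G(s)\le C$. Indeed, the terms with $s\ge t/2$ add up
to at most $1$. For $s<t/2$, (\ref{kesten}) and $G(s)\ge su_s$ bound the term by
$C/\sqrt{st}$. Using $\langle p_s,p_t\rangle\le u_t$ and $G(t)\to\infty$, we get
\begin{equation}\label{second}
\E\sum_x|h_x|^2\le2\sum_{t=1}^n\frac{u_t}{G(t)}\sum_{s=1}^t
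\frac{|\E\langle v_s,v_t\rangle|}{G(s)}\le CN\Theta+o(\Theta).
\end{equation}

\emph{The fourth moment of $h$.} For real weights $b_t$, $r\le t<2r$, we have
\begin{equation}\label{four}
\E\Bigl|\sum_tb_tv_t\Bigr|^4\le C_NG(r)^2\log^2(2r)\Bigl(\sum_tb_t^2\Bigr)^2.
\end{equation}
To see this, condition on the walk. The sum is then a function of independent
colors. The squares of the largest changes caused by recoloring single sites add
up to at most $C_N\ell\sum b_t^2$, where $\ell$ has the law of $\ell_{r+N}$.
McDiarmid's inequality and (\ref{local}) bound the fluctuation around the
conditional mean. The conditional means $\E[v_t\mid S]$ are bounded, centered
and $N$-dependent, so they contribute at most $C_N(\sum b_t^2)^2$.

Let $h^{(r)}$ be the part of $h$ coming from $r\le t<2r$. On this range
$\sum_tp_t(x)^2\le ru_r^2$ and $\sum_{t,x}p_t(x)^2\le ru_r\le G(r)$. So
(\ref{four}) gives $\E\sum_x|h_x^{(r)}|^4\le C_Nu_r\log^2(2r)$. Since
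$u_r\le Cr^{-1/2}$, Minkowski's inequality over dyadic $r$ yields
\begin{equation}\label{fourth}
\E\sum_x|h_x|^4\le C_N.
\end{equation}

\emph{Conclusion.} For a non-random summable $h$,
\begin{equation}\label{mgf}
\log\E\exp\sum_x\langle h_x,w_x\rangle\le4\sum_x|h_x|^2+C_N\sum_x|h_x|^4.
\end{equation}
For this, tile $\Z^d$ by cubes larger than the range of dependence of $w$, and
divide them into $2^d\le4$ classes so that the sums over the cubes of one class
are independent. Apply H\"older's inequality to the classes. For each cube use
orthonormality and the bound $\log\E e^Y\le\E Y^2+\|Y\|_\infty^4$, which holds
for every bounded centered $Y$.

Now apply (\ref{DV}) to $\lambda F$. By (\ref{mean}), (\ref{second}),
(\ref{fourth}) and (\ref{mgf}),
$$J_{n+N}\ge(\lambda/4-C\lambda^2)N\Theta-o(\Theta).$$
Take $\lambda$ small and independent of $N$. Then
$\liminf J_n/\log G(n)\ge cN$, and $N$ is arbitrary.
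\end{proof}

\subsection{Splitting the scenery into two layers}

It remains to prove (\ref{info}) when $\kappa\ge2$, and when $\kappa=1$ and
$q\ge3$. In both cases the scenery has two layers which are observed separately.
We use the first layer $\xi^\circ$ to narrow down the position of the walk. This
makes the second layer $\omega$ much more informative.

If $\kappa\ge2$, let $\mathbb L$ be the subgroup of index $\kappa$ from the
definition of the period, and let $\xi^\circ$ be the restriction of $\xi$ to
$\mathbb L$. It is observed by $(S_{\kappa t})$, which is a walk of period one on
$\mathbb L\cong\Z^d$. Below we use only times $t\equiv-1\pmod\kappa$ and sites
$x\in\mathbb L-e$. We put $\omega(x):=V(x)$ and $s:=1$.

If $\kappa=1$ and $q\ge3$, let $\xi^\circ(x):=\one_{\xi(x)\in\{1,2\}}$. Let
$\omega(x)$ be a nonzero centered function of $\xi(x)$ which vanishes unless
$\xi(x)\in\{1,2\}$. We use all times and sites, and choose $s$ below.

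In both cases the $\omega(x)$ are independent and centered given $\xi^\circ$.
Apply Proposition~\ref{first} and Lemma~\ref{test} to the first layer. For large
$m$ we obtain an $m$-test $\sT$ of size at most $2e^{-j}$ and power at least
$1/(2j^2)$, where
\begin{equation}\label{jm}
j\le Cm,\qquad j/\log G(m)\to\infty.
\end{equation}
In the second case, the probability that $\xi^\circ(-se)=0$ for all
$1\le s\le C\log j$ is at most $1/(4j^2)$. So we can choose $s\le C\log j$ such
that, with probability at least $j^{-3}$, the test accepts the true pair and
$\xi^\circ(-se)=1$.

Let $n:=m^b$, where the integer $b$ is fixed below. For the times $t\in[0,n]$
and sites $x\in\Lambda_n$ in use, let $f_t(x)$ be the indicator that $\sT$
accepts the scenery $T_{x+se}\xi^\circ$ together with the word
$(\xi^\circ(S_{t+s+\kappa i}))_{0\le i<m}$. Put
$$h_x:=\sum_t\omega(S_t)f_t(x),\qquad F:=\sum_x\omega(x)h_x.$$
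Then $h$ is a function of $(\xi^\circ,\chi^{2n})$. Apply (\ref{DV})
conditionally on $\xi^\circ$ to $\lambda F$, use Hoeffding's lemma, and optimize
over $\lambda$. This gives
\begin{equation}\label{snr}
J_{2n}\ge I(\xi;\chi^{2n}\mid\xi^\circ)\ge\frac{c(\E F)^2}{\E\sum_xh_x^2}.
\end{equation}

The indicators $f_t(x)$ depend only on $S$ and $\xi^\circ$. Conditioning on
these, we find
$$\E F=\sum_t\E\bigl[\omega(S_t)^2f_t(S_t);\,S_t\in\Lambda_n\bigr]\ge nj^{-C}.$$
For the inequality, require the $s$ steps after time $t$ to equal $e$, which has
probability $\mu(e)^s\ge j^{-C}$. In the same way, only pairs of times with
$S_t=S_{t'}$ contribute to $\E h_x^2$, so
$$\E\sum_xh_x^2\le C\,\E\Bigl[\ell_n\sum_{t,x}f_t(x)\Bigr].$$
Fix the path and $t$. For all but $Cm^9$ sites $x$, the box examined by
$f_t(x)$ contains none of the $m$ sites which produce the word. For these $x$ the
conditional probability that $f_t(x)=1$ is at most $2e^{-j}$. Together with
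(\ref{local}), this gives
$$\E\sum_xh_x^2\le CnG(n)(\log n)^2\,(m^9+ne^{-j}).$$
By (\ref{green}), (\ref{jm}) and (\ref{snr}), for large $m$,
$$J_{2n}\ge\frac c{(\log n)^2}\min\Bigl(\frac{\sqrt n}{m^{C}},\
\frac{e^{j/2}}{G(n)}\Bigr),$$
where the exponent $C$ does not depend on $b$.

Fix $b$ so that the first term in the minimum is at least $m$. There are
infinitely many $m$ with $G(m^b)\le G(m)^{2b}$, since otherwise iteration would
contradict $G(n)\le C\sqrt n$. For large such $m$, (\ref{jm}) and (\ref{green})
show that the second term is at least $G(m)^4\ge c(\log n)^4$. So
$J_{2n}\ge c(\log n)^2$ for infinitely many $n$, and (\ref{info}) is proved.

\section{Reconstruction from the forward observations}\label{whole}

We can now prove Theorem~\ref{main}. Condition (\ref{info}) holds by
Section~\ref{growth}. By Proposition~\ref{same}, the law of $\xi$ given the
two-sided record $\chi$ is a.s.\ concentrated on one equivalence class. It
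remains to dispense with half of the record.

Fix a Borel linear order on $\Omega$ to break ties. Let $\zeta$ be the heaviest
atom of the measure $\nu$ in Lemma~\ref{predict}. It is $\sG$-measurable and is
a.s.\ a translate of $\xi$. So the law of $\zeta$ given $\chi$ is a.s.\
concentrated on the class of $\xi$. By the conditional independence in
Lemma~\ref{predict}, this law coincides with the law of $\zeta$ given $\chi^-$.
Equivalence classes are countable, so the latter has a heaviest atom. That atom
is a measurable function of $\chi^-$ and is a.s.\ equivalent to $\xi$.

Finally, apply this conclusion to the walk with steps $-X$. The pair formed by
the scenery and the backward record of that walk has the same law as
$(\xi,\chi^+)$. This gives the map $\sA$. \qed

\section{A recurrent walk for which reconstruction fails}\label{fails}

We prove Theorem~\ref{counter} by hiding a single defect. The walk makes rare
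jumps so long that, after one of them, the neighborhood of the origin cannot be
told apart from its many copies. In this section $C$ is an absolute constant.

\subsection{The walk}

We choose integers $2\le L_1<L_2<\cdots$ inductively, and put $q_1:=1$ and
$q_{k+1}:=q_kL_k^{-2}$. A step has \emph{level} $k$ with probability
proportional to $q_k$, and is then uniform on $[-L_k,L_k]$. We take $L_k$ so
large that $q_kL_k^2\ge\sum_{i<k}q_iL_i^2$. For $|\theta|\le L_k^{-2}$,
$$1-\varphi(\theta)\le\sum_{i\le k}q_iL_i^2\theta^2+2\sum_{i>k}q_i\le6q_{k+1}.$$
Hence $\int(1-\varphi)^{-1}\ge1/(Cq_k)$ for every $k$. The walk is symmetric and
irreducible, and it is recurrent by the Chung--Fuchs criterion.

Let $\xi^*$ be obtained from $\xi$ by increasing the color at $0$ by one, modulo
$q$. Its law is equivalent to that of $\xi$, and a.s.\ $\xi^*\not\approx\xi$. If
reconstruction were possible, then $P_{\xi,1}$ and $P_{\xi^*,1}$ would be a.s.\
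mutually singular. We choose the $L_k$ so that their expected total variation
distance is less than $1/2$.

\subsection{Epochs and segments}

\emph{Epoch} $k$ begins with the first step of level at least $k$ and ends just
before the first step of level greater than $k$. It may be empty. It consists of
\emph{segments}, each made of a jump of level $k$ followed by steps of lower
level. The expected number of segments is at most $L_k^2$.

The total length of the lower-level steps in a segment is stochastically bounded
by an integrable variable $Y$ whose law does not depend on $L_k,L_{k+1},\dots$.
One can take $L_{k-1}$ times a geometric variable of parameter $q_k/2$, with
$L_0:=0$. The same bound holds for the total length of all steps before
epoch~$k$.

Modify the walk so that the first jump of each epoch is made from $0$. For
epoch $k$ this costs at most $(1+\E Y)/L_k$ in total variation. After this
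change the epochs are independent, given the scenery and the sequence of levels.
It is therefore enough to prove the following statement. For every
$\varepsilon>0$, if $L:=L_k$ is large enough, then the joint laws of the levels
and colors in epoch $k$, under $\xi$ and under $\xi^*$, have expected total
variation distance at most $C\varepsilon$. We can then take
$\varepsilon=\varepsilon_k$ with a sufficiently small sum.

A sum of $i$ jumps of level $k$ has atoms at most $C/(L\sqrt i)$. Summing over
the segments, we obtain the basic estimate:
\begin{equation}\label{landings}
\begin{array}{l}
\mbox{for each site, the expected number of segments of epoch $k$}\\
\mbox{whose jump lands there, or which end there, is at most $C$.}
\end{array}
\end{equation}

\subsection{Hiding the defect}

We choose $R$, $M$, $R'$, $D$ and $L$, in this order. By (\ref{landings}) and
$\E Y<\infty$, there is $R\ge1$ such that, except with probability
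$\varepsilon$, no segment landing outside $[-R,R]$ visits $0$. Let $M$ be an odd
integer larger than $R\varepsilon^{-3}$. Choose $R'>R$ with
$MR\,P(Y>R'-R)\le\varepsilon$.

Every finite pattern occurs infinitely often in $\xi$. So there is $D$ such
that, with probability at least $1-\varepsilon$, we can find sites
$z_1=0,z_2,\dots,z_M$ with the following properties:
\begin{itemize}
\item the windows $z_i+[-R',R']$ are disjoint and contained in $[-D,D]$;
\item these windows carry the same pattern, apart from their centers;
\item half of $z_2,\dots,z_M$ have color $\xi(0)$, and the other half have color
$\xi^*(0)$.
\end{itemize}
Fix such a scenery, and let $\eta$ be $\xi$ or $\xi^*$.

We define an auxiliary epoch. Call a jump of level $k$ from $y$ \emph{special} if
$[-D,D]\subset y+[-L,L]$ and the jump lands in some $z_i+[-R,R]$. After a special
jump, move the walker by $-z_i$, and during that segment read the color of $0$ as
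$\eta(z_i)$. During all other segments read the color of $0$ as $1$. Sites other
than $0$ are read as usual.

Couple the auxiliary epoch with the true one in $\eta$, using the same levels,
the same lower-level steps and, as long as possible, the same landing points
before the moves. The records agree unless one of four things happens. We bound
their probabilities by (\ref{landings}) for the true walk.
\begin{itemize}
\item A segment landing outside $[-R,R]$ visits $0$. This has probability at most
$\varepsilon$.
\item A special segment leaves its window. This has probability at most
$C\varepsilon$.
\item The landing points fail to agree after a special segment. The two walkers
are then at most $D$ apart, so this has probability at most $CMRD/L$.
\item A jump which is not special lands in $[-R,R]$. The true walker must then
jump from within $2D$ of $\pm L$, so this has probability at most $CD^2/L$.
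\end{itemize}
For large $L$ the total is at most $C\varepsilon$. By (\ref{landings}) and
Markov's inequality, there are also at most $n_0:=\lceil MR/\varepsilon\rceil$
special jumps, except with probability $C\varepsilon$.

The auxiliary path has the same law for $\xi$ and for $\xi^*$. The indices $i$ of
the special jumps are i.i.d.\ uniform on $\{1,\dots,M\}$, and are independent of
that path and of the levels. So the two auxiliary records differ only through
the i.i.d.\ colors $\eta(z_i)$. These take the value $\xi(0)$ with probability
$\frac12+\frac1{2M}$ under $\xi$ and $\frac12-\frac1{2M}$ under $\xi^*$, and the
value $\xi^*(0)$ otherwise. By Pinsker's inequality, the laws of the first $n_0$
of them are at total variation distance at most
$C\sqrt{n_0}/M\le C\varepsilon$. This proves the statement about epoch $k$, and
with it Theorem~\ref{counter}. \qed

\end{document}
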